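\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}

\title[Milnor's problem in cartography]{Convex regions of maximal distortion\\ and Milnor's problem in cartography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least bi-Lipschitz distortion with which a region of the unit sphere can be mapped into the plane. In 1969 Milnor computed it for spherical caps, and asked whether the cap is the worst among all convex regions of given area. We prove that it is, and that it is the only worst region: a convex region of area $2\pi(1-\cos\alpha)$ has a planar map of distortion at most $\log(\alpha/\sin\alpha)$. Adapting a method of Katzourakis and Moser from the Calculus of Variations in $\mathrm L^\infty$, we attach a dual function to the minimisers of an auxiliary supremal functional by a penalised $\ell^p$ approximation. A sharp isoperimetric inequality for dual functions excludes all non-degenerate minimisers, and this produces the map.
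\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec1}

Let $\Sp\subseteq\R^3$ be the unit sphere, with metric tensor $g$, geodesic distance $d$ and area measure $|\cdot|$. Given $U\subseteq \Sp$ and an injective map $f:U\to\R^2$, we consider the supremal functional
\begin{equation}\label{1.1}
\dis(f):=\sup_{x\neq y}\,\log\frac{|f(x)-f(y)|}{d(x,y)}\;-\;\inf_{x\neq y}\,\log\frac{|f(x)-f(y)|}{d(x,y)},
\end{equation}
called the \emph{distortion} of $f$, and we set $\delta(U):=\inf_f\dis(f)$. These quantities were studied by Milnor \cite{Mi}. He proved that for a cap $D_\alpha$ of radius $\alpha$ the azimuthal equidistant projection is optimal, so that
\begin{equation}\label{1.2}
\delta(D_\alpha)=\log\frac{\alpha}{\sin\alpha},\qquad\text{where }\ |D_\alpha|=2\pi(1-\cos\alpha).
\end{equation}
He also asked whether, among all geodesically convex regions of given area, the cap requires the largest distortion. We are not aware of any earlier solution. \emph{Our aim is to answer this question affirmatively, and to settle the case of equality.}

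It is instructive to look first at conformal maps. For these, the logarithm of the scale solves a Poisson equation, and by a theorem of Chebyshev and Grave its oscillation is least when it is constant on the boundary (see \cite{Mi}). The best conformal map of $D_\alpha$ is stereographic, and has distortion $-2\log\cos(\alpha/2)$. For small $\alpha$ this is about $\alpha^2/4$, whereas \eqref{1.2} is about $\alpha^2/6$, so conformal maps cannot answer the question. Without conformality, the minimisation of \eqref{1.1} is a vectorial and non-convex problem in $\mathrm L^\infty$, with no maximum principle.

\begin{definition}[Convex regions and polygons]
A \emph{convex region} is a set of positive area of the form $\Sp\cap C$, where $C\neq\R^3$ is a convex cone. A \emph{polygon} is a convex region which is the spherical convex hull of a finite subset of an open hemisphere.
\end{definition}

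A convex region lies in a closed hemisphere, so its area is at most $2\pi$. We define $\Lambda:[0,2\pi]\to[0,\infty)$ by $\Lambda(0):=0$ and
\[
\Lambda\big(|D_\alpha|\big):=\log\frac{\alpha}{\sin\alpha},\qquad 0<\alpha\le\frac\pi2 .
\]

\begin{theorem}[Solution of Milnor's problem]\label{thmA}
Every convex region $U\subseteq\Sp$ admits a map $f:U\to\R^2$ with $\dis(f)\le\Lambda(|U|)$.
\end{theorem}

\begin{theorem}[Uniqueness of the extremal region]\label{thmB}
A convex region $U$ satisfies $\delta(U)=\Lambda(|U|)$ if and only if its closure is a cap.
\end{theorem}

\begin{corollary}[Sharp linear bound]\label{corC}
Every convex region satisfies
\[
\delta(U)\le\frac{\log(\pi/2)}{2\pi}\,|U|<\frac{|U|}{4\pi},
\]
and the first inequality is an equality for a hemisphere. In particular, the least distortion is smaller than the fraction of the sphere that $U$ occupies.
\end{corollary}

The map of Theorem \ref{thmA} is bi-Lipschitz, but it is not explicit. We make no claim about the differentiability or the uniqueness of optimal maps.

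We now describe the two results behind these theorems. The plan is to shrink a finite subset of $U$ \emph{inside the sphere} until it is flat, and to pay for each loss of area with a controlled amount of distortion. Let $X=(x_1,\dots,x_k)$, $k\ge2$, be distinct points of an open hemisphere. For a configuration $Y=(y_1,\dots,y_k)$ of distinct points of $\Sp$, we put
\[
s_{ij}(Y):=\log\frac{d(y_i,y_j)}{d(x_i,x_j)},\qquad s_{\max}:=\max_{i<j}s_{ij},\qquad s_{\min}:=\min_{i<j}s_{ij},
\]
and $\dis(Y):=s_{\max}(Y)-s_{\min}(Y)$. The admissible class is the open set
\[
\mathcal C(X):=\{Y: s_{\max}(Y)<0\}
\]
of strict contractions of $X$. Every $Y\in\mathcal C(X)$ lies in an open hemisphere (Lemma \ref{lemAlt}). We write $K(Y)$ for its spherical convex hull and $A(Y):=|K(Y)|$. Given $\e>0$ and $\Psi\in \mathrm C^1([0,2\pi])$ with $\Psi(0)=0$ and $\Psi'>0$, we define
\begin{equation}\label{1.3}
\F_{\e,\Psi}(Y):=\dis(Y)-\frac{\e}{s_{\max}(Y)}+(1+\e)\Psi\big(A(Y)\big),\qquad Y\in\mathcal C(X).
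\end{equation}
All three terms are non-negative. The middle one keeps minimising sequences away from $\{s_{\max}=0\}$.

\begin{definition}[Dual functions]\label{defDual}
Let $K$ be a polygon. A Lipschitz function $u:K\to\R$ is a \emph{dual function of mass at most $N$} if
\[
u\le-1\ \text{ on }\partial K,\qquad \int_Ku>0,\qquad \nabla^2u+ug\ge-M\ \text{ in }\operatorname{int}K,
\]
for some measure $M$ with values in the positive semi-definite symmetric tensors and with $\int\tr M\le N$. The last of the three conditions is meant in the sense of distributions.
\end{definition}

\begin{theorem}[Necessity of a dual function]\label{thmD}
Suppose that $Y$ minimises $\F_{\e,\Psi}$ in $\mathcal C(X)$ and that $A(Y)>0$. Then $K(Y)$ carries a dual function of mass at most
\[
\frac1{(1+\e)\Psi'(A(Y))}.
\]
\end{theorem}

To state the second result, we introduce for $0<r\le\pi/2$ the functions
\begin{equation}\label{1.4}
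V(r):=1-r\cot r,\qquad h(r):=\frac{r\sin r}{V(r)}.
\end{equation}

\begin{theorem}[Isoperimetric inequality for dual functions]\label{thmE}
Let $K$ be a polygon with $|K|=|D_\alpha|$, which carries a dual function of mass at most $N$.

\smallskip
\noindent\emph{(i)} We have $N\ge2\pi h(\alpha)=1/\Lambda'(|K|)$.

\smallskip
\noindent\emph{(ii)} Let $0<\sigma\le\alpha/4$. Suppose that every smooth open set $E\subseteq K$ with $|E|=|D_r|$ and $r\ge\alpha-2\sigma$ satisfies $(1-\sigma)\Per(E)^2\ge(2\pi\sin r)^2$. Then
\[
N\ge2\pi\min\big\{h(\alpha-\sigma),\ h(\alpha)+\sigma^3/2\big\}.
\]
\end{theorem}

For $\Psi=\Lambda$, the bounds in Theorems \ref{thmD} and \ref{thmE} contradict each other. Minimising sequences must therefore degenerate to flat configurations, and these give the desired maps. The model for Theorem \ref{thmE} is the radial function
\[
u=-\cos(\alpha-r)+\frac{h(\alpha)}{\sin\alpha}\sin(\alpha-r)
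\]
on $D_\alpha$, which has mean zero and mass $2\pi h(\alpha)$.

We turn to earlier work. Besides \eqref{1.2} and the conformal theory, the closest result that we know is the bi-Lipschitz parametrisation theorem of Bonk and Lang \cite{BL}, which is sharp for cones. Applied to a convex region completed by a flat collar, it gives $\delta(U)\le-\log(1-|U|/2\pi)$. For small regions this is three times the sharp bound, and it becomes infinite for a hemisphere.

Our strategy comes from the paper \cite{KM} of Katzourakis and Moser on second order supremal functionals. They approximate a given minimiser by minimisers of $\mathrm L^p$ functionals, using a penalisation term that goes back to \cite{Mo}. The rescaled Euler--Lagrange equations produce in the limit an auxiliary function solving a linear equation, and the conclusions are drawn from the nodal set of that function. Theorem \ref{thmD} is the counterpart of their necessity theorem, and in Theorem \ref{thmE} the family of all level sets takes over the role of the nodal set. Since our configurations are finite, the approximation step is much simpler than theirs, and amounts to a non-smooth multiplier rule. Dual objects for vectorial first order problems in $\mathrm L^\infty$ are studied in \cite{KM2}.

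Several other ingredients are borrowed. The lifting of a stress to a piecewise linear function is due to Maxwell \cite{Ma}. Connelly, Demaine and Rote \cite{CDR} used it to exclude stresses and thereby obtain motions of planar linkages. The rearrangement argument follows Talenti \cite{T}. A Euclidean relative of the mass in Definition \ref{defDual} is the Hessian--Schatten variation, for which the extremality of cones is studied in \cite{ABC}.

Section \ref{section2} contains our conventions, the reduction to finite sets, the first variation formulas and the lifting construction. The main results are proved in Section \ref{section3}.

\section{Preliminaries and auxiliary results}\label{section2}

\subsection{Notation and standard facts}
We write $t_-:=\max\{-t,0\}$. For a symmetric tensor $B$, we denote by $\tr B_-$ the sum of the negative parts of its eigenvalues. If $e$ is a unit vector, $M\ge0$ and $B\ge-M$, then
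\begin{equation}\label{2.1}
\max\{-\tr B,\,-B(e,e),\,0\}\le\tr B_-\le\tr M .
\end{equation}
We use the spherical isoperimetric inequality \cite{BZ}: if $|E|=|D_r|$, then $\Per(E)\ge2\pi\sin r$, with equality only when $E$ is a cap up to a nullset.

A closed convex region $\Sp\cap C$ corresponds to the Euclidean convex body $C\cap\{|x|\le1\}$. Hence Blaschke's selection theorem applies to convex regions, and their Hausdorff convergence implies that the area of the symmetric difference tends to zero. The function $A$ is continuous on configurations that lie in an open hemisphere, as one sees in a gnomonic chart.

\subsection{The comparison functions}

\begin{lemma}\label{lemV}
On $(0,\pi/2]$ we have
\begin{gather}
0<V\le1,\qquad V'\ge\tfrac23r,\qquad V\le\tfrac\pi4V',\label{2.2}\\
(V'\sin^2r)'=2\sin^2r,\qquad V'\sin r+V\cos r=r\sin r.\label{2.3}
\end{gather}
The function $h$ decreases strictly from $3$ to $\pi/2$, and $\Lambda'(|D_r|)=1/(2\pi h(r))$. In particular, $\Lambda$ is convex and is an admissible choice of $\Psi$ in \eqref{1.3}.
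\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lemV}}]
The Taylor series $V=r^2/3+r^4/45+\cdots$ converges for $|r|<\pi$, and all its coefficients of even order $\ge2$ are positive. Thus $V'\ge 2r/3$ and $2V\le rV'$, and \eqref{2.2} follows because $V(\pi/2)=1$. The formula $V'=(r-\sin r\cos r)/\sin^2r$ gives \eqref{2.3}. The function $1/h$ is the product of the positive and strictly increasing functions $V/r^2$ and $r/\sin r$. Finally, the derivatives of $\log(r/\sin r)$ and $|D_r|$ are $V/r$ and $2\pi\sin r$.
\end{proof}

\subsection{Finite subsets and their contractions}

\begin{lemma}\label{lemFinite}
Let $U$ be a convex region, and let $X_1\subseteq X_2\subseteq\cdots$ be finite subsets of $\operatorname{int}U$ with dense union. Then each $X_j$ lies in an open hemisphere, $A(X_j)\le|U|$, and $\delta(X_j)\nearrow\delta(U)$. If this limit is finite, then the infimum $\delta(U)$ is attained.
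\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lemFinite}}]
The first two claims follow from convexity. Clearly $\delta(X_j)$ increases to a limit $\delta_*\le\delta(U)$. Suppose that $\delta_*<\infty$. Choose $f_j:X_j\to\R^2$ with $\dis(f_j)\le\delta_*+1/j$, normalised to have Lipschitz constant $1$ and to vanish at a fixed point of $X_1$. A diagonal subsequence converges on $\bigcup_jX_j$ to a map $f$ with
\[
e^{-\delta_*}d(x,y)\le|f(x)-f(y)|\le d(x,y).
\]
This map extends to $\overline U$ with the same bounds.
\end{proof}

\begin{lemma}\label{lemAlt}
Let $X$, $\e$ and $\Psi$ be as in \eqref{1.3}.

\smallskip
\noindent\emph{(i)} Every $Y\in\mathcal C(X)$ lies in an open hemisphere.

\smallskip
\noindent\emph{(ii)} We have $\limsup_{\e\to0}\,\inf\F_{\e,\Psi}\le\Psi(A(X))$.

\smallskip
\noindent\emph{(iii)} If $\inf\F_{\e,\Psi}<\delta(X)$, then $\F_{\e,\Psi}$ has a minimiser $Y$ with $A(Y)>0$.
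\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lemAlt}}]
(i) A finite subset of $\Sp$ lies in an open hemisphere if and only if its Euclidean convex hull omits the origin. For $Y\in\mathcal C(X)$ we have $y_i\cdot y_j\ge x_i\cdot x_j$ for all $i,j$. Hence $|\sum\theta_iy_i|^2\ge|\sum\theta_ix_i|^2>0$ for all convex combinations.

(ii) Choose a cap of radius less than $\pi/2$ containing $X$. For $0<t<1$, the map $(r,\vartheta)\mapsto(tr,\vartheta)$, in polar coordinates about its centre, has Lipschitz constant less than $1$ on this cap. The image $X^t$ of $X$ therefore belongs to $\mathcal C(X)$, and
\[
\limsup_{\e\to0}\,\inf\F_{\e,\Psi}\le\dis(X^t)+\Psi(A(X^t)).
\]
Now let $t\to1$.

(iii) Since distortion is subadditive under composition, every $Y\in\mathcal C(X)$ satisfies
\begin{equation}\label{2.4}
\delta(X)\le\dis(Y)+\delta(Y)\le\F_{\e,\Psi}(Y)+\delta(Y).
\end{equation}
Let $(Y^j)$ be a minimising sequence. Then $\dis(Y^j)$ is bounded, and $s_{\max}(Y^j)$ stays away from $0$. If $s_{\max}(Y^j)\to-\infty$ along a subsequence, the diameter of $Y^j$ tends to zero. Then $\delta(Y^j)\to0$ by \eqref{1.2}, and \eqref{2.4} contradicts the hypothesis. So all $s_{ij}(Y^j)$ are bounded, and a subsequence converges to some $Y\in\mathcal C(X)$. By continuity, $Y$ is a minimiser. If $A(Y)=0$, then $Y$ lies on an arc of a great circle of length less than $\pi$. In that case $\delta(Y)=0$, and \eqref{2.4} gives a contradiction again.
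\end{proof}

\subsection{Variations of lengths and of the area of the hull}\label{subVar}
In this subsection and the next, $Y$ is a configuration of distinct points in an open hemisphere, and $K:=K(Y)$ has positive area. We write $[i,j]$ for the oriented shortest arc from $y_i$ to $y_j$, and $d_{ij}$ for its length. We also set
\[
n_{ij}:=\frac{y_i\times y_j}{|y_i\times y_j|},\qquad m_{ij}:=\frac{y_i+y_j}{1+y_i\cdot y_j}.
\]
The vector $m_{ij}$ is a positive multiple of the midpoint of $[i,j]$, and
\begin{equation}\label{2.5}
m_{ij}\cdot y_i=m_{ij}\cdot y_j=1,\qquad m_{ij}\cdot n_{ij}=0,\qquad m_{ij}\cdot x\ge1\ \text{ for }x\in[i,j].
\end{equation}
The \emph{positive side} of $[i,j]$ is the side where $n_{ij}\cdot x>0$. We orient $\partial K$ so that $K$ lies on its positive side.

Some points of $Y$ may lie on $\partial K$ without being vertices, and then $A$ is not differentiable at $Y$. Let $\mathcal Q$ be the family of index sets $Q$ which contain the indices of all vertices of $K$, and contain only indices of points of $\partial K$. For $Q\in\mathcal Q$, let $\mathcal E(Q)$ be the set of ordered pairs of indices in $Q$ that are consecutive along $\partial K$. Fix $o\in\operatorname{int}K$. For $Z=(z_1,\dots,z_k)$ near $Y$, let $A_Q(Z)$ be the sum of the areas of the triangles $oz_iz_j$ over $(i,j)\in\mathcal E(Q)$.

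\begin{lemma}\label{lemVar}
Near $Y$, the functions $A_Q$ are smooth and $A=\max_{Q\in\mathcal Q}A_Q$. For a variation $v=(v_i)$ with $v_i\in T_{y_i}\Sp$, put $\xi_i:=y_i\times v_i$. Then, at $Y$,
\begin{equation}\label{2.6}
\D d_{ij}(v)=n_{ij}\cdot(\xi_j-\xi_i),\qquad \D A_Q(v)=-\sum_{(i,j)\in\mathcal E(Q)}m_{ij}\cdot(\xi_j-\xi_i).
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lemVar}}]
For $Z$ near $Y$, the triangles defining $A_Q(Z)$ are non-degenerate, do not overlap, and lie in $K(Z)$. Hence $A_Q$ is smooth and $A_Q\le A$. Under a small perturbation, vertices of the hull remain vertices and interior points remain interior. The cyclic order about $o$ of the points that were on $\partial K$ is also preserved. So the vertex indices of $K(Z)$ form a set $Q\in\mathcal Q$ with $A_Q(Z)=A(Z)$.

The unit tangents of $[i,j]$ at its endpoints are $e_i=n_{ij}\times y_i$ and $e_j=n_{ij}\times y_j$. We have $\D d_{ij}(v)=e_j\cdot v_j-e_i\cdot v_i$ and $e_i\cdot v_i=n_{ij}\cdot\xi_i$, and similarly at $y_j$. This proves the first formula.

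Next, $\D A_Q(v)$ is the integral over $\partial K$ of the outward normal velocity $\phi$. On $[i,j]$, with $(i,j)\in\mathcal E(Q)$, the function $\phi$ solves the Jacobi equation $\phi''+\phi=0$. Its boundary values are $-n_{ij}\cdot v_i=e_i\cdot\xi_i$ and $e_j\cdot\xi_j$, so its integral is
\[
\tan(d_{ij}/2)\,(e_i\cdot\xi_i+e_j\cdot\xi_j).
\]
This equals $-m_{ij}\cdot(\xi_j-\xi_i)$, because $m_{ij}=y_i+\tan(d_{ij}/2)e_i=y_j-\tan(d_{ij}/2)e_j$, while $\xi_i\perp y_i$ and $\xi_j\perp y_j$.
\end{proof}

\subsection{Lifting a stress}
The following is a spherical version of Maxwell's construction, with an additional term coming from the area.

\begin{lemma}\label{lemLift}
Let $\omega_{ij}\in\R$ for $i<j$, and let $\theta_Q\ge0$ with $\sum_Q\theta_Q=1$. Suppose that
\begin{equation}\label{2.7}
\sum_{i<j}\omega_{ij}\D d_{ij}+\sum_{Q\in\mathcal Q}\theta_Q\D A_Q=0\ \text{ at }Y,\qquad\text{and}\qquad\sum_{i<j}\omega_{ij}d_{ij}>0 .
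\end{equation}
Then $K$ carries a dual function of mass at most $\sum_{i<j}(\omega_{ij})_-\,d_{ij}$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lemLift}}]
Consider the $1$-chain with coefficients in $\R^3$
\[
\Gamma:=\sum_{i<j}\omega_{ij}n_{ij}\,[i,j]-\sum_{Q\in\mathcal Q}\theta_Q\sum_{(i,j)\in\mathcal E(Q)}m_{ij}\,[i,j].
\]
Note that $n_{ij}[i,j]=n_{ji}[j,i]$. Let $\gamma_i\in\R^3$ be the coefficient of the point $y_i$ in $\partial\Gamma$. By \eqref{2.6} and \eqref{2.7}, we have $\sum_i\gamma_i\cdot\xi_i=0$ for all $\xi_i\in T_{y_i}\Sp$. Moreover, $\gamma_i\cdot y_i=0$. Indeed, the vectors $n_{ij}$ are orthogonal to $y_i$, and for each $Q\ni i$ the contributions of the incoming and the outgoing arc cancel by \eqref{2.5}. Hence all $\gamma_i$ vanish, and $\Gamma$ is a cycle.

Let $W$ be the $\R^3$-valued winding number of $\Gamma$, computed in a gnomonic chart. It is locally constant off the arcs and vanishes outside $K$. When an arc is crossed towards its positive side, $W$ increases by the coefficient of that arc; the coefficients of overlapping arcs are added. We define
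\[
u(x):=W(x)\cdot x,\qquad x\in\operatorname{int}K .
\]
Each arc either lies in $\partial K$ or has its relative interior in $\operatorname{int}K$. We call the latter arcs \emph{inner}. Across an inner arc, $u$ changes by the linear function $\omega_{ij}n_{ij}\cdot x$, which vanishes on the arc. Thus $u$ extends to a Lipschitz function on $K$. Restrictions of linear functions to $\Sp$ solve $\nabla^2u+ug=0$, and therefore
\begin{equation}\label{2.8}
\nabla^2u+ug=\sum_{\text{inner arcs}}\omega_{ij}\,n_{ij}\otimes n_{ij}\ \mathcal H^1|_{[i,j]}\qquad\text{in }\operatorname{int}K.
\end{equation}
This gives the required bound on the mass.

Let $x\in\partial K\setminus Y$, and let $\nu$ be the outward unit normal at $x$. Write $\omega(x)$ for the sum of the $\omega_{ij}$ over the arcs that contain $x$. Write $m_Q(x)$ for the vector $m_{ij}$, where $(i,j)\in\mathcal E(Q)$ and $x\in[i,j]$. On the inner side of $\partial K$, near $x$, we have
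\[
W=-\omega(x)\nu-\sum_Q\theta_Qm_Q(x).
\]
By \eqref{2.5}, it follows that $u(x)\le-1$ and $\partial_\nu u(x)=-\omega(x)$. Taking the trace in \eqref{2.8} and using the divergence theorem, we conclude that
\[
2\int_Ku=\sum_{\text{inner arcs}}\omega_{ij}d_{ij}-\int_{\partial K}\partial_\nu u=\sum_{i<j}\omega_{ij}d_{ij}>0.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{section3}

We begin with the penalised approximation.

\begin{proof}[\textbf{Proof of Theorem \ref{thmD}}]
\textbf{Step 1.} Write $\F:=\F_{\e,\Psi}=G(s_{\max},s_{\min},A)$, where
\[
G(a_1,a_2,a_3):=a_1-a_2-\e/a_1+(1+\e)\Psi(a_3).
\]
At the point corresponding to $Y$, the partial derivatives of $G$ are
\[
\mu:=1+\frac{\e}{s_{\max}(Y)^2}>1,\qquad-1,\qquad\lambda:=(1+\e)\Psi'(A(Y))>0 .
\]
Let $\mathcal B\subseteq\mathcal C(X)$ be a compact neighbourhood of $Y$ on which Lemma \ref{lemVar} applies. We replace the maxima and the minimum by logarithms of $\ell^p$ norms:
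\[
s^p_{\max}:=\frac1p\log\sum_{i<j}e^{ps_{ij}},\qquad s^p_{\min}:=-\frac1p\log\sum_{i<j}e^{-ps_{ij}},\qquad A^p:=\frac1p\log\sum_{Q\in\mathcal Q}e^{pA_Q}.
\]
These functions are smooth. As $p\to\infty$, they converge uniformly on $\mathcal B$ to $s_{\max}$, $s_{\min}$ and $A$. For large $p$, let $Z_p$ minimise
\[
\F_p(Z):=G\big(s^p_{\max}(Z),s^p_{\min}(Z),A^p(Z)\big)+\sum_i|z_i-y_i|^2
\]
over $\mathcal B$. From $\F_p(Z_p)\le\F_p(Y)$ we get
\[
\F(Z_p)+\sum_i|z_{p,i}-y_i|^2\le\F(Y)+o(1).
\]
Since $Y$ minimises $\F$, this forces $Z_p\to Y$. So for large $p$, the point $Z_p$ is interior to $\mathcal B$ and $\D\F_p(Z_p)=0$.

\step2 The differentials of $s^p_{\max}$ and $s^p_{\min}$ are convex combinations of the $\D s_{ij}=\D d_{ij}/d_{ij}$, and that of $A^p$ is a convex combination of the $\D A_Q$. Along a subsequence, the weights at $Z_p$ converge to probability vectors $(a_{ij})$, $(b_{ij})$ and $(\theta_Q)$ respectively. The differential of the penalisation tends to zero. In the limit we obtain
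\[
\sum_{i<j}(\mu a_{ij}-b_{ij})\frac{\D d_{ij}}{d_{ij}}+\lambda\sum_Q\theta_Q\D A_Q=0\qquad\text{at }Y.
\]
Put $\omega_{ij}:=(\mu a_{ij}-b_{ij})/(\lambda d_{ij})$. Then
\[
\sum_{i<j}\omega_{ij}d_{ij}=\frac{\mu-1}\lambda>0,\qquad\sum_{i<j}(\omega_{ij})_-\,d_{ij}\le\frac1\lambda .
\]
Lemma \ref{lemLift} now gives the result.
\end{proof}

Next we prove the isoperimetric inequality. The superlevel sets of a dual function may have holes, and the Gauss--Bonnet formula then has terms of the wrong sign. We fill the holes, and show that the resulting error is outweighed by the plateaus which the filling creates.

\begin{proof}[\textbf{Proof of Theorem \ref{thmE}}]
\textbf{Step 1: smoothing.} Let $u_0$ be the given dual function and fix $N'>N$. For small $\eta>0$ we have $\int_K(u_0-\eta)>0$. Choose a polygon $K'\subseteq\operatorname{int}K$ so close to $K$ that $u_0-\eta<-1$ on $\partial K'$ and $\int_{K'}(u_0-\eta)>0$. Now average $u_0-\eta$ over rotations, against a smooth probability density on $\mathrm{SO}(3)$ supported close to the identity. The result is smooth near $K'$, and still satisfies both strict inequalities. The operator $\nabla^2+g$ commutes with rotations. So by \eqref{2.1}, the integral over $K'$ of the trace of its negative part is at most $N+2\eta|K|$.

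Taking $\eta$ small and making a further $\mathrm C^2$-small perturbation, we obtain a Morse function $u$ near $K'$, with $-1$ as a regular value, such that $B:=\nabla^2u+ug$ satisfies
\begin{equation}\label{3.1}
u<-1\ \text{ on }\partial K',\qquad\int_{K'}u>0,\qquad\int_{K'}\tr B_-\le N'.
\end{equation}
It suffices to prove both estimates with $N'$ in place of $N$.

\step{2: filled level sets} Let $T:=\max_{K'}u>0$. For $-1\le t<T$, consider the component of $\Sp\setminus\{x\in K':u(x)>t\}$ which contains $\Sp\setminus K'$, and let $E_t$ be its complement. The sets $E_t$ decrease in $t$, and
\[
K'\cap\{u>t\}\subseteq E_t\subseteq K'.
\]
If $t$ is a regular value, then $E_t$ is a non-empty finite union of smooth discs with disjoint closures. On $\partial E_t$ we have $u=t$, and $\nabla u$ points into $E_t$.

Define $\rho(t)$ by $|E_t|=|D_{\rho(t)}|$, and put $\beta:=\rho(-1)<\alpha<\pi/2$. On an interval of regular values, $\partial E_t$ moves by the normalised gradient flow of $u$. There $\rho$ is smooth and
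\begin{equation}\label{3.2}
-2\pi\sin\rho(t)\,\rho'(t)=\int_{\partial E_t}\frac1{|\nabla u|}>0 .
\end{equation}
Thus $\rho$ is strictly decreasing, with finitely many jumps. Also $\rho(t)\to0$ as $t\to T$, because the maxima of $u$ are non-degenerate.

Let $w:[0,\beta]\to[-1,T]$ be the generalised inverse of $\rho$. It is continuous, non-increasing, and smooth off a finite set, so it is absolutely continuous. It satisfies $w(\beta)=-1$. The jumps of $\rho$ correspond to finitely many disjoint closed intervals in $(0,\beta)$ on which $w$ is constant. We denote their union by $P$. By the layer-cake formula,
\begin{equation}\label{3.3}
\int_{E_t}u\le t|E_t|+\int_t^T|E_\tau|\,d\tau=2\pi\int_0^{\rho(t)}w(s)\sin s\,ds .
\end{equation}
Since $u\le-1$ on $K'\setminus E_{-1}$, it follows from \eqref{3.1} and \eqref{3.3} that
\[
J:=\int_0^\beta w(s)\sin s\,ds>0 .
\]

\step{3: a differential inequality} Let $t\in(-1,T)$ be a regular value and $r:=\rho(t)$. Set
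\[
\Theta(r):=\frac{\Per(E_t)^2}{(2\pi\sin r)^2}\ge1 .
\]
By the Cauchy--Schwarz inequality and \eqref{3.2}, we have $\int_{\partial E_t}|\nabla u|\ge2\pi\Theta(r)|w'(r)|\sin r$. Combining this with \eqref{2.1}, the divergence theorem and \eqref{3.3}, we obtain
\begin{equation}\label{3.4}
\int_{E_t}\tr B_-\ge\int_{\partial E_t}|\nabla u|-2\int_{E_t}u\ge2\pi\Theta(r)|w'(r)|\sin r-4\pi\int_0^rw\sin s\,ds .
\end{equation}

Let $H$ be the union of the curves $\partial E_\tau$ over the regular values $\tau\in(-1,t)$. It is disjoint from $E_t$. On $\partial E_\tau$, let $e$ be a unit tangent and let $\kappa$ be the geodesic curvature with respect to the inward normal. Then $-B(e,e)=\kappa|\nabla u|-u$. Since $E_\tau$ consists of at least one disc, the Gauss--Bonnet formula gives
\[
\int_{\partial E_\tau}\kappa\ge2\pi-|E_\tau|=2\pi\cos\rho(\tau).
\]
Using \eqref{2.1}, the coarea formula and \eqref{3.2}, and then integrating by parts, we find
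\begin{equation}\label{3.5}
\begin{split}
\frac1{2\pi}\int_H\tr B_-&\ge\int_r^\beta(-w')\cos s\,ds-\int_{(r,\beta)\setminus P}w\sin s\,ds\\
&=w(r)\cos r+\cos\beta-2\int_r^\beta w\sin s\,ds+\int_{(r,\beta)\cap P}w\sin s\,ds .
\end{split}
\end{equation}
We now set
\[
b:=\max\Big\{\frac{N'}{2\pi},\frac\pi2\Big\},\qquad c:=b-\cos\beta+2J,\qquad\ell(r):=\int_{(r,\beta)\cap P}w_-\sin s\,ds,
\]
and note that $c\ge\pi/2-1>1/2$. Adding \eqref{3.4} and \eqref{3.5}, and using \eqref{3.1}, we arrive at
\begin{equation}\label{3.6}
\Theta(r)|w'(r)|\sin r+w(r)\cos r\le c+\ell(r)\qquad\text{for a.e. }r\in(0,\beta)\setminus P.
\end{equation}

\step{4: the plateaus} Define
\[
q:=-w'\sin r+w\cos r,\qquad R:=c+\ell-q-\frac\pi4\,w_-\mathbf 1_P .
\]
We claim that
\begin{equation}\label{3.7}
R\ge0\ \text{ a.e.\ on }(0,\beta),\qquad R\ge\frac14\ \text{ a.e.\ on }P\cap\{w\le0\}.
\end{equation}
Off $P$, this follows from \eqref{3.6}.

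Let $[r_1,r_2]$ be a component of $P$ on which $w>0$. Letting $r\nearrow r_1$ in \eqref{3.6} gives $w(r_1)\cos r_1\le c+\ell(r_1)$. On $[r_1,r_2]$, the functions $w$ and $\ell$ are constant and the cosine decreases. Hence $R\ge0$ there.

On $P\cap\{w\le0\}$ we have $q=-w_-\cos r$ a.e., and $w_-\le1$. Since $\cos r\ge\cos\beta$ and $J>0$,
\[
c+w_-\cos r\ge w_-(c+\cos r)\ge\frac\pi2\,w_- .
\]
Consequently $R\ge\frac12(c+w_-\cos r)\ge\frac14$, which proves \eqref{3.7}.

\step{5: integration} We integrate $R$ against $V'$. An integration by parts and the first identity in \eqref{2.3} give
\[
\int_0^\beta qV'\,dr=V'(\beta)\sin\beta+\int_0^\beta w\,\frac{(V'\sin^2r)'}{\sin r}\,dr=V'(\beta)\sin\beta+2J .
\]
Fubini's theorem and \eqref{2.2} give
\[
\int_0^\beta\ell V'\,dr=\int_Pw_-V\sin r\,dr\le\frac\pi4\int_Pw_-V'\,dr .
\]
With the second identity in \eqref{2.3}, it follows that
\[
\begin{split}
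\int_0^\beta RV'\,dr&\le cV(\beta)-V'(\beta)\sin\beta-2J\\
&=bV(\beta)-\beta\sin\beta-2J\big(1-V(\beta)\big)\le V(\beta)\big(b-h(\beta)\big).
\end{split}
\]
As $0<V(\beta)\le1$ and $R\geq0$, we infer that $b\ge h(\beta)+\int_0^\beta RV'\,dr$. In particular $b>\pi/2$, so $b=N'/2\pi$. Therefore
\begin{equation}\label{3.8}
\frac{N'}{2\pi}\ge h(\beta)+\int_0^\beta RV'\,dr .
\end{equation}
Since $h(\beta)>h(\alpha)$, this proves (i).

\step{6: the improvement} Assume now the hypothesis of (ii). If $\beta\le\alpha-\sigma$, then \eqref{3.8} gives $N'\ge2\pi h(\alpha-\sigma)$. Otherwise, put $I:=(\beta-\sigma,\beta)$. For $r\in I$ we have $r\ge\alpha-2\sigma\ge2\sigma$, and hence $\sin r\ge\sigma$ and $V'(r)\ge\sigma$. Moreover, $\Theta\ge1/(1-\sigma)$ a.e.\ on $I\setminus P$. By \eqref{3.6}, a.e.\ on $I\setminus P$ we have both
\[
R\ge\sigma|w'|\sin r\qquad\text{and}\qquad R\ge\sigma(c+\ell-w\cos r).
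\]
Together with \eqref{3.7} and $\sigma<1/2$, this shows that
\[
R\ge\sigma^2|w'|\ \text{ a.e.\ on }I,\qquad R\ge\sigma/2\ \text{ a.e.\ on }I\cap\{w\le0\}.
\]
Either $w\le0$ throughout $I$, or else $\int_I|w'|\ge1$, because $w(\beta)=-1$. In both cases $\int_IRV'\,dr\ge\sigma^3/2$, and (ii) follows from \eqref{3.8}.
\end{proof}

We can now answer Milnor's question.

\begin{proof}[\textbf{Proof of Theorem \ref{thmA}}]
Let $X$ be a finite subset of an open hemisphere, and let $\e>0$. Suppose that $\inf\F_{\e,\Lambda}<\delta(X)$. By Lemma \ref{lemAlt}(iii), there is a minimiser $Y$ with $A(Y)>0$. By Theorem \ref{thmD}, the polygon $K(Y)$ carries a dual function of mass at most $1/((1+\e)\Lambda'(A(Y)))$. This contradicts Theorem \ref{thmE}(i).

Hence $\delta(X)\le\inf\F_{\e,\Lambda}$ for every $\e>0$, and Lemma \ref{lemAlt}(ii) yields
\[
\delta(X)\le\Lambda(A(X)).
\]
We apply this to the sets $X_j$ of Lemma \ref{lemFinite}. As $\Lambda$ is increasing, we get $\delta(U)\le\Lambda(|U|)$, and the infimum $\delta(U)$ is attained.
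\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corC}}]
The function $\Lambda$ is convex, with $\Lambda(0)=0$ and $\Lambda(2\pi)=\log(\pi/2)<1/2$. Now use Theorem \ref{thmA} and \eqref{1.2}.
\end{proof}

It remains to treat the case of equality.

\begin{proof}[\textbf{Proof of Theorem \ref{thmB}}]
Caps give equality by \eqref{1.2}. For the converse we may assume that $U$ is closed, since bi-Lipschitz maps extend to the closure. Suppose that $U$ is not a cap, but that $\delta(U)=\Lambda(a)$, where $a:=|U|=|D_\alpha|$. Then $U$ is not a hemisphere, so $a<2\pi$. We call a polygon \emph{$\eta$-close} if its Hausdorff distance from some isometric image of $U$ is less than $\eta$.

\step1 We claim that there are $\eta,\gamma\in(0,1)$ with the following property. If an $\eta$-close polygon $K$ carries a dual function of mass at most $N$, then
\begin{equation}\label{3.9}
N\ge\frac{1+\gamma}{\Lambda'(|K|)}.
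\end{equation}
First, for some small $\sigma>0$, every $\sigma$-close polygon satisfies the hypothesis of Theorem \ref{thmE}(ii) with this $\sigma$. If not, then after applying isometries we find polygons $K_j\to U$ and sets $E_j\subseteq K_j$ with
\[
|E_j|\to a,\qquad\limsup_{j}\Per(E_j)\le2\pi\sin\alpha .
\]
Then $\mathbf 1_{E_j}\to\mathbf 1_U$ in $\mathrm L^1$, and lower semicontinuity gives $\Per(U)\le2\pi\sin\alpha$. So $U$ is a cap, contrary to our assumption.

With $\sigma$ fixed, the quotient
\[
\frac{\min\{h(\alpha'-\sigma),\,h(\alpha')+\sigma^3/2\}}{h(\alpha')}
\]
is continuous in $\alpha'$ and exceeds $1$ at $\alpha'=\alpha$. Hence \eqref{3.9} holds for sufficiently small $\eta\le\sigma$ and $\gamma$.

\step2 Let $0<\tau<a$. Choose a continuous function $\chi:[0,2\pi]\to[0,1]$ with $\chi=0$ on $[0,a-\tau]$ and $\chi(a)=1$. Define $\Psi$ by
\[
\Psi(0)=0,\qquad\Psi'=\frac{\Lambda'}{1+\gamma\chi}.
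\]
Then $\Psi(a)<\Lambda(a)=\delta(U)$. Let $X_j$ be as in Lemma \ref{lemFinite}, and take $X:=X_j$ with $j\ge1/\tau$ so large that $\delta(X)>\Psi(a)$. Since $\Psi(a)\geq\Psi(A(X))$, Lemma \ref{lemAlt} provides $\e>0$ and a minimiser $Y$ of $\F_{\e,\Psi}$ with $A(Y)>0$ and
\begin{equation}\label{3.10}
\dis(Y)+\Psi(A(Y))\le\F_{\e,\Psi}(Y)<\delta(X)\le\Lambda(a).
\end{equation}
By Theorem \ref{thmD}, the polygon $K:=K(Y)$ carries a dual function of mass at most
\[
\frac{1+\gamma\chi(|K|)}{(1+\e)\Lambda'(|K|)}.
\]
By Step 1, $K$ is not $\eta$-close. By Theorem \ref{thmE}(i), we have $\chi(|K|)>0$, and so $|K|>a-\tau$. Since $\Psi=\Lambda$ on $[0,a-\tau]$ and $\Psi'\ge\Lambda'/2$, inequality \eqref{3.10} implies
\[
\dis(Y)+\tfrac12\big(\Lambda(|K|)-\Lambda(a-\tau)\big)\le\Lambda(a)-\Lambda(a-\tau).
\]

\step3 Letting $\tau\to0$, we obtain indices $j_l\to\infty$ and contractions $\Phi_l:X_{j_l}\to\Sp$ whose distortions tend to zero. The hulls $K_l$ of their images are not $\eta$-close, and $|K_l|\to a$. Along a subsequence, $K_l$ converges to a convex region $K_\infty$ of area $a$, and $\Phi_l$ converges on $\bigcup_jX_j$. The limit extends to a map $\Phi:U\to K_\infty$ with
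\[
d(\Phi(x),\Phi(y))=\zeta\,d(x,y)\qquad\text{for all }x,y\in U,
\]
for a constant $\zeta\in[0,1]$. If $\zeta=0$, then the diameter of $K_l$ tends to zero, which is impossible. So $\zeta>0$.

Take a small equilateral triangle in $\operatorname{int}U$, with side $s$ and circumradius $r$. Then $\Phi$ maps its vertices and its centre to those of an equilateral triangle with side $\zeta s$ and circumradius $\zeta r$. The relation $\sin(s/2)=\frac{\sqrt3}2\sin r$ gives
\[
\frac sr=\sqrt3\Big(1-\frac{r^2}{24}+O(r^4)\Big),
\]
an analytic function of $r$ which is strictly decreasing for small $r>0$. Therefore $\zeta=1$. So $\Phi$ preserves scalar products, and is the restriction of an isometry of $\Sp$.

The closed convex regions $\Phi(U)\subseteq K_\infty$ have the same area, and hence they coincide. Thus $K_l$ is $\eta$-close for large $l$. This contradiction completes the proof.
\end{proof}

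\end{document}
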